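\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\LIP}{\mathrm{LIP}}
\newcommand{\XX}{\mathsf X}
\newcommand{\YY}{\mathsf Y}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\dist}{\mathsf d}
\newcommand{\mass}{\mathsf m}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\let\epsilon\varepsilon

\title{Constancy of the dimension in higher codimension on $\RCD$ spaces}
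\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\XX$ be a possibly collapsed $\RCD(K,N)$ space of essential dimension $n$. We prove that, for every $k<n$, the points at which all tangent cones have essential dimension at most $k$ form a set of codimension at least $n-k+1$ with respect to the reference measure. This bound is optimal whenever $k<n<N$.

In particular, outside a set of codimension two every point has an $n$-dimensional tangent cone. The result follows from a quantitative packing estimate for the balls that look lower dimensional, in which each ball is weighted by the inverse square of its volume ratio.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the points at which a space with Ricci curvature bounded from below has the wrong dimension. An $\RCD(K,N)$ space $(\XX,\dist,\mass)$ with $N<\infty$ has an \emph{essential dimension} $n$: the set $\mathcal R_n$ of points whose only tangent cone is $\RR^n$ has full measure. This was proved by Colding and Naber \cite{CN} for Ricci limits and by Bru\`e and Semola \cite{BS} in general, after \cite{CC,MN}. Geometric Measure Theory needs such information on negligible sets as well. Bru\`e, Pasqualetto and Semola \cite{BPS}, using \cite{Deng}, showed that the dimension is constant \emph{in codimension one}, in the sense that perimeter measures are concentrated on $\mathcal R_n$. The Rank-One Theorem and the description of subgraphs of $\BV$ functions by Antonelli, Brena and Pasqualetto \cite{ABPrank,ABP} rest on this fact. Our aim is to determine how far the dimension can drop in each higher codimension.
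\smallskip

Let then $(\XX,\dist,\mass)$ be an $\RCD(K,N)$ space of essential dimension $n$. Its tangent cones have essential dimension at most $n$, by \cite{KL,Kit}. For $1\le k<n$ we consider
\[
\DD^k\coloneqq\{x\in\XX:\text{ every tangent cone at $x$ has essential dimension at most $k$}\}.
\]
These sets are empty if $\XX$ is non-collapsed, but not in general: the metric horn of Cheeger and Colding \cite[Example 8.77]{CC} is a five-dimensional Ricci limit whose tangent cone at the tip is a half-line. We measure their size by the codimension $s$ Hausdorff measure
\[
\HH^{-s}(E)\coloneqq\sup_{\delta>0}\,\inf\Big\{\sum_i\frac{\mass(B_{r_i}(x_i))}{r_i^s}\,:\,E\subseteq\bigcup_iB_{r_i}(x_i),\ r_i<\delta\Big\},
\]
and we say that $E$ has \emph{codimension at least $c$} if $\HH^{-s}(E)=0$ for every $s<c$. The measure $\HH^{-1}$ is the one which dominates total variations of $\BV$ functions.
\smallskip

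For non-collapsed spaces, the size of the singular set is governed by the Cheeger--Colding stratification \cite{CC} and by its quantitative version \cite{ChN}. Both depend on tangent cones being metric cones. In the collapsed case this property fails, and so do its consequences: Pan and Wei \cite{PW} found Ricci limits in which the most singular points form a set of Hausdorff dimension larger than $n$. On the positive side, Ren \cite{Ren} recently proved that no point of a Ricci limit has $\RR^k$, with $k<n$, as its only tangent cone. That theorem does not apply to horn points, and \cite{BPS} only shows that $\DD^{n-1}$ is negligible for perimeter measures. We know of no earlier bound on the codimension of $\DD^k$ that reaches two, or that improves as $k$ decreases.
\smallskip

Our first result says that the stratification by dimension obeys a sharp codimension estimate, with no assumption on collapsing.

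\begin{thm}\label{thm:main}
Let $K\in\RR$ and $N<\infty$, and let $(\XX,\dist,\mass)$ be an $\RCD(K,N)$ space of essential dimension $n$. Then, for every $1\le k<n$,
\[
\HH^{-s}(\DD^k)=0\qquad\text{for every }s<n-k+1.
\]
\end{thm}

\begin{thm}\label{thm:sharp}
Let $1\le k<n$ be integers, let $N>n$, and let $s>n-k+1$. Then there is an $\RCD(0,N)$ space of essential dimension $n$ such that $\HH^{-s}(\DD^k)>0$.
\end{thm}

\begin{cor}\label{cor:cap}
In the setting of Theorem \ref{thm:main}, every point outside a set of codimension at least two has a tangent cone of essential dimension $n$. The set $\DD^k$ has zero $p$-capacity for $1<p<n-k+1$. In particular, if $n\ge3$, then $\DD^{n-2}$ is polar for Brownian motion.
\end{cor}

These statements apply in particular to collapsed Ricci limit spaces. We deduce Theorem \ref{thm:main} from an estimate at a definite scale, for which we need two definitions. By \cite[Theorem 4.1]{AHT}, the density $\Theta(x)\coloneqq\lim_{r\searrow0}\mass(B_r(x))/(\omega_nr^n)$ exists in $(0,\infty)$ for $\mass$-a.e.\ $x$. Its logarithm is locally integrable, see Proposition \ref{prop:density}.

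\begin{defn}[Volume ratio]
For $x\in\XX$ and $r>0$ we set
\[
v(x,r)\coloneqq\frac{\mass(B_r(x))}{\omega_nr^n}\exp\Big(-\fint_{B_r(x)}\log\Theta\dd\mass\Big),\qquad\Xi(x,r)\coloneqq\frac{\mass(B_r(x))}{v(x,r)^2}.
\]
\end{defn}

The quantity $v$ is unaffected by rescalings of $\dist$ and $\mass$. On a Riemannian manifold it is the usual volume ratio.

\begin{defn}[Effective strata]
Let $\CC_k$ be the class of unbounded pointed $\RCD(0,N)$ spaces of essential dimension at most $k$ whose unit ball has measure one; thus $\CC_0=\varnothing$. Let $\mathrm{dist}_k(x,t)$ be the pointed measured Gromov--Hausdorff distance from $(\XX,t^{-1}\dist,\mass(B_t(x))^{-1}\mass,x)$ to $\CC_k$, with $\mathrm{dist}_0=+\infty$. We set
\[
\DD^k_{\delta,r}\coloneqq\{x\in\XX:\mathrm{dist}_k(x,t)\le\delta\text{ for every }t\in[r,1]\text{ of the form }t=2^{-l},\ l\in\mathbb Z\}.
\]
\end{defn}

\begin{thm}\label{thm:quant}
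Let $1\le k<n\le N$ and $\eta\in(0,1)$. There are $\delta,C>0$, depending only on $N$ and $\eta$, with the following property. Let $(\XX,\dist,\mass)$ be an $\RCD(-\delta,N)$ space of essential dimension $n$, let $x_0\in\XX$ and $r\in(0,1]$, and let $S\subseteq\DD^k_{\delta,r}\cap B_1(x_0)$ be $r$-separated. Then
\begin{equation}\label{eq:quant}
\sum_{x\in S}\Xi(x,r)\le C\,r^{n-k+1-\eta}\,\Xi(x_0,1).
\end{equation}
Consequently,
\begin{equation}\label{eq:mink}
\mass\big(B_r(\DD^k_{\delta,r}\cap B_1(x_0))\big)\le\frac{C\,r^{n-k+1-\eta}}{v(x_0,1)^2}\,\mass(B_1(x_0)).
\end{equation}
\end{thm}

For a Riemannian $n$-manifold, \eqref{eq:quant} reads
\[
\sum_{x\in S}\frac{r^n}{\mathrm{vol}(B_r(x))}\le\frac{C\,r^{1-k-\eta}}{\mathrm{vol}(B_1(x_0))},
\]
a summed form of the Bishop--Gromov inequality on the collapsed region.

Two questions are left open. We do not settle the endpoint $s=n-k+1$, so we do not know whether $\DD^{n-1}$ is polar. Moreover, as in the classical stratification, $\DD^k$ is defined by a condition on \emph{all} tangent cones. We do not estimate the larger set where \emph{some} tangent cone has dimension less than $n$.
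\smallskip

Let us describe the proof. When spaces of dimension $n$ converge to a space $\YY$ of dimension $k$, the $j=n-k$ lost directions leave on $\YY$ a function $\beta$, which plays the role of the logarithm of the volume of the fibers. We show that, in a weak sense,
\begin{equation}\label{eq:heuristic}
\Ric_\YY\ge\tfrac1j\,\mathrm d\beta\otimes\mathrm d\beta,
\end{equation}
where $\Ric_\YY$ is the Bakry--\'Emery tensor. It matters that the constant involves $j$ and not $N$. We then restrict \eqref{eq:heuristic} to the geodesics issuing from a point. Along each of them, $e^{-2\beta}$ times the volume density grows at most like the power $-j$ of the distance from the cut point. Integration along the geodesic gains one power, which accounts for the $+1$ in Theorem \ref{thm:main}. An induction on $k$ handles the places where $\YY$ collapses in turn.

Several ingredients come from earlier work. The smooth model for \eqref{eq:heuristic} is Lott's computation for Riemannian submersions \cite{Lott}. The construction of $\beta$ uses an integration by parts formula for $\log\Theta$ due to Ren \cite[Theorem 1.2]{Ren}, which follows a formula for $\HH^n$ in \cite{BGHZ}. Since we need scale invariant bounds, we give a different proof of it, with a heat kernel tensor in the spirit of \cite{AHPT}. The weight $\Xi$ is suggested by Ren's corrected entropy, and for manifolds it also appears in the scalar curvature bound of \cite{HHL}. The proofs occupy Section \ref{sec:main}, while Section \ref{sec:prel} lists the results that we quote.

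\section{Preliminaries}\label{sec:prel}

\subsection{Metric measure spaces}
All spaces are geodesic, contain more than one point, and carry a measure of full support. We may assume $N\ge2$. Unless otherwise stated, $C$ denotes a constant depending only on $N$. A set is \emph{$r$-separated} if its points have mutual distances at least $r$, and $f_B$ is the average of $f$ on $B$.

Suppose that $\mass$ is doubling at scales comparable to $R$ and below, and that
\begin{equation}\label{eq:bmo}
\fint_B|f-f_B|^2\dd\mass\le C
\end{equation}
for all balls of radius at most $R$. Then the averages of $f$ on two intersecting balls of comparable radii differ by a bounded amount. By chaining,
\begin{equation}\label{eq:chain}
\fint_{B_r(x')}|f-f_{B_r(x)}|\dd\mass\le C\Big(1+\frac{\dist(x,x')}r\Big)\qquad\text{for }r\le R.
\end{equation}
If $R=\infty$, the John--Nirenberg inequality gives \eqref{eq:bmo} with any finite exponent in place of $2$.

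\subsection{RCD spaces}
We use the calculus of \cite{Gigli}. The tangent module has dimension $n$, so that the metric tensor $g$ satisfies $|g|^2=\tr g=n$.

\subsubsection{Heat flow and second order calculus}
Let $P_t$ and $p_t$ be the heat flow and the heat kernel of an $\RCD(-1,N)$ space. By \cite{JLZ,Davies}, for $t,\epsilon\in(0,1]$,
\begin{equation}\label{eq:gauss}
\frac{e^{-\dist(x,y)^2/((4-\epsilon)t)}}{C_\epsilon\,\mass(B_{\sqrt t}(x))}\le p_t(x,y),\qquad
\big(p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\big)(x,y)\le\frac{C_\epsilon\,e^{-\dist(x,y)^2/((4+\epsilon)t)}}{\mass(B_{\sqrt t}(x))},
\end{equation}
with derivatives in either variable. The reverse Poincar\'e inequality \cite{AGS} states that
\begin{equation}\label{eq:reverse}
(1-e^{-2t})|\nabla P_tf|^2\le P_t(f^2).
\end{equation}
For $\zeta\coloneqq(2-\dist(x,\cdot))^+$ we have the weighted Poincar\'e inequality \cite{Sturm96}
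\begin{equation}\label{eq:wp}
\inf_{c\in\RR}\int|f-c|^2\zeta^2\dd\mass\le C\int|\nabla f|^2\zeta^2\dd\mass.
\end{equation}

A vector field is \emph{admissible} if it has the form $V=\rho\nabla u$ with $\rho\in\LIP_c(\XX)$ and $u\in D(\Delta)$. In this case $\nabla V=\nabla\rho\otimes\nabla u+\rho\Hess u$. On an $\RCD(K,N)$ space, for $\rho\ge0$, the Bochner inequality \cite{Gigli} reads
\begin{equation}\label{eq:bochner}
\Gamma_2[u;\rho]\coloneqq\int\big(\Delta u\Div(\rho\nabla u)-\Hess u(\nabla u,\nabla\rho)\big)\dd\mass\ge\int\rho\big(|\Hess u|^2+K|\nabla u|^2\big)\dd\mass.
\end{equation}
For a test function $u$, the left-hand side is the integral of $\rho$ against the measure $\mathbf\Gamma_2(u)$. Using \eqref{eq:bochner} with $\rho^2$ and $K=-1$ we get
\begin{equation}\label{eq:hess}
\int|\nabla V|^2\dd\mass\le C\int\Big(\rho^2(\Delta u)^2+(\rho^2+|\nabla\rho|^2)|\nabla u|^2\Big)\dd\mass.
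\end{equation}
Thanks to the cut-off functions of \cite{MN}, it is enough here that $u$ be locally in the domain of the Laplacian near the support of $\rho$.

\subsubsection{Convergence and tangents}\label{sub:conv}
Convergence of spaces is meant in the pointed measured Gromov--Hausdorff sense. It is realized in a proper space $\ZZ$, and the unit ball around the base point has measure one. Pointed $\RCD(K,N)$ spaces form a compact class, on which the essential dimension is lower semicontinuous \cite{Kit}. Hence $\CC_k$ is compact, and $x\in\DD^k$ if and only if $\mathrm{dist}_k(x,t)\to0$ as $t\searrow0$.

We use weak and strong convergence of functions along $\XX_i\to\YY$ as in \cite{AH}. Heat kernels converge locally uniformly and strongly in $W^{1,2}$ \cite{AHT}. We call a function on $\YY$ \emph{regular} if it has the form $u=P_tf$ with $t>0$ and $f\in C_c(\ZZ)$. We then write $u_i$ for the function given by the same formula on $\XX_i$. The functions $u_i,|\nabla u_i|,\Delta u_i$ are uniformly bounded. For regular $u,u'$, the functions $u_i$, $\Delta u_i$ and $\nabla u_i\cdot\nabla u_i'$ converge strongly in $L^2$ to their counterparts on $\YY$ \cite{AH}. Regular functions are dense in $D(\Delta)$ for the graph norm.

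\subsubsection{Transport rays and entropic interpolation}\label{sub:transport}
Let $(\YY,\dist,\mass)$ be an $\RCD(0,N)$ space and $o\in\YY$. By \cite{CMo,CMi}, there are a probability space $(Q,\mathfrak q)$ and a measurable family of minimizing unit speed geodesics $\gamma_q\colon[0,\ell_q)\to\YY$, starting at $o$ and otherwise disjoint, such that
\begin{equation}\label{eq:polar}
\mass=\int_Q(\gamma_q)_*(w_q\,\mathcal L^1)\dd\mathfrak q(q).
\end{equation}
The densities $w_q$ are positive and locally Lipschitz on $(0,\ell_q)$, and
\begin{equation}\label{eq:mcp}
-\frac{N-1}{\ell_q-t}\le(\log w_q)'(t)\le\frac{N-1}t.
\end{equation}

Let $\mu_0,\mu_1$ be probability measures with bounded densities and supports, and let $(\mu_t)$ be the unique $W_2$-geodesic joining them. Gigli and Tamanini \cite{GT} prove the following. For $\epsilon\in(0,1)$ there are bounded, boundedly supported $f^\epsilon,g^\epsilon\ge0$ such that the probability measures
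\[
\mu^\epsilon_t=\rho^\epsilon_t\mass,\qquad\rho^\epsilon_t\coloneqq P_{\epsilon t/2}f^\epsilon\,P_{\epsilon(1-t)/2}g^\epsilon,
\]
join $\mu_0$ to $\mu_1$. The densities $\rho^\epsilon_t$ are bounded uniformly in $t$ and $\epsilon$, and $W_2(\mu^\epsilon_t,\mu_t)\to0$ uniformly as $\epsilon\searrow0$. For $t\in(0,1)$ the function $\vartheta^\epsilon_t\coloneqq\frac\epsilon2\log(P_{\epsilon(1-t)/2}g^\epsilon/P_{\epsilon t/2}f^\epsilon)$ is locally a test function. The entropy $\Ent(\mu^\epsilon_t)=\int\rho^\epsilon_t\log\rho^\epsilon_t\dd\mass$ is continuous on $[0,1]$, and on $(0,1)$
\begin{equation}\label{eq:GT}
\partial_t\rho^\epsilon_t+\Div(\rho^\epsilon_t\nabla\vartheta^\epsilon_t)=0,\qquad\frac{\mathrm d^2}{\mathrm dt^2}\Ent(\mu^\epsilon_t)\ge\int\rho^\epsilon_t\dd\mathbf\Gamma_2(\vartheta^\epsilon_t).
\end{equation}

\section{Main results}\label{sec:main}

We first study the volume ratio of a single space, then its behavior along a collapsing sequence. The theorems are proved in Section \ref{sub:proofs}.

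\subsection{Auxiliary results}
We start from an exact formula for the gradient of the entropy of the heat kernel,
\[
S_\sigma(z)\coloneqq-\int p_\sigma(z,y)\log p_\sigma(z,y)\dd\mass(y).
\]

\begin{lem}\label{lem:noether}
Let $\XX$ be an $\RCD(-1,N)$ space and $\sigma\in(0,1]$. There are a symmetric $2$-tensor $A_\sigma$ and a function $e_\sigma$ such that $|A_\sigma|+|e_\sigma|\le C$ and
\begin{equation}\label{eq:noether}
\int(S_\sigma+e_\sigma)\Div V\dd\mass=\int A_\sigma:\nabla V\dd\mass\qquad\text{for every admissible }V.
\end{equation}
As $\sigma\searrow0$, we have $A_\sigma\to g$ in $L^2_{\rm loc}$ and $e_\sigma\to0$ weakly$^*$ in $L^\infty$.
\end{lem}

\begin{proof}
Set $L(x,y)\coloneqq\log p_\sigma(x,y)$. For $s\in(0,\sigma)$ consider $a\coloneqq p_s(\cdot,x)$ and $b\coloneqq p_{\sigma-s}(\cdot,y)$ as functions of a variable $z$. Writing $\iint$ for integration in $(x,y)$, define
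\[
A_\sigma\coloneqq\int_0^\sigma\!\!\iint L\,(\nabla a\otimes\nabla b+\nabla b\otimes\nabla a)\dd s,\qquad
e_\sigma\coloneqq\int_0^\sigma\!\!\iint L\,(\nabla a\cdot\nabla b+a\Delta b)\dd s.
\]

\emph{Bounds.} Since $\int\nabla b\dd\mass(y)=0$, in the definition of $A_\sigma(z)$ we can replace $L$ with $L+\log\mass(B_{\sqrt\sigma}(z))$. By \eqref{eq:gauss} and volume comparison, the absolute value of the latter is at most
\[
C\big(1+\dist(x,z)^2/\sigma+\dist(y,z)^2/\sigma\big).
\]
Thus $|A_\sigma|\le C\int_0^\sigma(s(\sigma-s))^{-1/2}\dd s\le C$, and the same holds for the first term of $e_\sigma$. For the second term we use
\[
\int L\,\Delta b\dd\mass(y)=-\int\nabla_yL\cdot\nabla_yp_{\sigma-s}(z,y)\dd\mass(y).
\]
By \eqref{eq:gauss} with $\epsilon$ small, $|\nabla_yL|\le C\sigma^{-1/2}e^{\dist(x,y)^2/(100\sigma)}$. Therefore $|\iint L\,a\Delta b|\le C(\sigma(\sigma-s))^{-1/2}$, and $|e_\sigma|\le C$.

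\emph{The identity.} By density we may assume that $V=\rho\nabla u$ with $u$ a test function. As $\partial_sa=\Delta a$ and $\partial_sb=-\Delta b$, integration by parts gives
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\int a\nabla b\cdot V\dd\mass
&=\int\big((\Delta a\,\nabla b+\Delta b\,\nabla a)\cdot V+a\Delta b\Div V\big)\dd\mass\\
&=\int\big((\nabla a\cdot\nabla b+a\Delta b)\Div V-(\nabla a\otimes\nabla b+\nabla b\otimes\nabla a):\nabla V\big)\dd\mass.
\end{align*}
We multiply by $L$ and integrate in $x,y,s$. The vector field $\iint L\,a\nabla b$ has the following weak limits in $L^2_{\rm loc}$:
\begin{align*}
\int L(z,y)\nabla_zp_\sigma(z,y)\dd\mass(y)&=-\nabla S_\sigma(z)&&\text{as }s\searrow0,\\
\int p_\sigma(z,x)\nabla_zL(x,z)\dd\mass(x)=\int\nabla_zp_\sigma(z,x)\dd\mass(x)&=0&&\text{as }s\nearrow\sigma.
\end{align*}
For the second limit, note that $\int L\,\nabla b\dd\mass(y)=\nabla P_{\sigma-s}L(x,\cdot)$. This is dominated by $C\sigma^{-1/2}e^{\dist(x,z)^2/(50\sigma)}$, by the bound on $\nabla_yL$. We obtain \eqref{eq:noether}.

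\emph{The limit.} We have $e_\sigma=\Div\int_0^\sigma\!\iint L\,a\nabla b\dd s$, and this vector field is bounded by $C\sqrt\sigma$. Hence $e_\sigma\to0$ weakly$^*$.

The tensor $A_\sigma$ is invariant under parabolic rescaling and under multiplication of $\mass$ by a constant. On $\RR^n$ it equals $g$, because there $\partial_{x_\alpha}\partial_{y_{\alpha'}}L=\delta_{\alpha\alpha'}/(2\sigma)$. Moreover $|A_\sigma-g|^2=|A_\sigma|^2-2\tr A_\sigma+n$, and the first two terms are integrals of products of values of $L$ and scalar products of gradients of heat kernels. Blow up at $z\in\mathcal R_n$ with scale $\sqrt\sigma$. The convergence of heat kernels and the domination above give
\[
\lim_{\sigma\searrow0}\fint_{B_{\sqrt\sigma}(z)}|A_\sigma-g|^2\dd\mass=0.
\]
We integrate this in $z$ over a bounded set. Fubini's theorem and doubling then show that $A_\sigma\to g$ in $L^2_{\rm loc}$.
\end{proof}

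In the next statement, item ii) and the fact that $\log\Theta\in L^2_{\rm loc}$ are due to Ren \cite{Ren}.

\begin{prop}\label{prop:density}
Let $\XX$ be an $\RCD(-1,N)$ space. Then the following hold.
\begin{enumerate}[label=\roman*)]
\item The function $\log\Theta$ satisfies \eqref{eq:bmo} on all balls of radius at most $1$.
\item For $\rho\in\LIP_c(\XX)$ and $u\in D(\Delta)$,
\[
\int\log\Theta\,\Div(\rho\nabla u)\dd\mass=\int(\rho\tr\Hess u+\nabla\rho\cdot\nabla u)\dd\mass.
\]
\item $v(x,r)\le C$ for every $x\in\XX$ and $r\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove \eqref{eq:bmo} for $S_\sigma$, uniformly in $\sigma$. The locally bounded function $F\coloneqq S_\sigma+e_\sigma$ satisfies
\begin{equation}\label{eq:dual}
\Big|\int F\Div V\dd\mass\Big|\le C\int|\nabla V|\dd\mass
\end{equation}
for admissible $V$. This inequality is scale invariant, so it suffices to consider a ball $B_1(x)$. Let $\zeta$ be as in \eqref{eq:wp}. Subtract a constant from $F$ so that $\int F\zeta^2\dd\mass=0$, and set $D\coloneqq\|\zeta F\|_{L^2}$. By \eqref{eq:wp} and the Riesz theorem, there is $u\in W^{1,2}_{\rm loc}(B_2(x))$ with
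\[
\Div(\zeta^2\nabla u)=\zeta^2F,\qquad\|\zeta\nabla u\|_{L^2}\le CD.
\]
Then $\Delta u\in L^2_{\rm loc}(B_2(x))$ and $\|\zeta^2\Delta u\|_{L^2}\le CD$. The fields $V_\epsilon\coloneqq((\zeta-\epsilon)^+)^2\nabla u$ are admissible. They satisfy $\|\nabla V_\epsilon\|_{L^2}\le CD$ by \eqref{eq:hess}, and $\Div V_\epsilon\to\zeta^2F$ in $L^2$. Now \eqref{eq:dual} gives $D^2\le CD\,\mass(B_2(x))^{1/2}$. As $e_\sigma$ is bounded, \eqref{eq:bmo} holds for $S_\sigma$.

Set $H_\sigma\coloneqq S_\sigma-\frac n2\log(4\pi e\sigma)$. Blowing up at the points of $\mathcal R_n$ where $\Theta$ is positive and finite, and using \eqref{eq:gauss}, we see that $H_\sigma\to\log\Theta$ almost everywhere. Together with \eqref{eq:bmo}, this shows that $H_\sigma$ stays bounded in $L^2_{\rm loc}$ as $\sigma\searrow0$. Hence the convergence holds strongly in $L^1_{\rm loc}$ and weakly in $L^2_{\rm loc}$. Item i) follows, and ii) is the limit of \eqref{eq:noether}.

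For iii), let $I_s(z)\coloneqq\int|\nabla_zp_s(z,y)|^2/p_s(z,y)\dd\mass(y)$. Let $\xi$ be a unit vector field. Applying \eqref{eq:reverse} to a countable dense family of functions $f$, we get by duality
\[
\int\frac{(\xi\cdot\nabla_zp_s(z,y))^2}{p_s(z,y)}\dd\mass(y)\le\frac1{1-e^{-2s}}\le\frac1{2s}+1\qquad\text{for a.e.\ }z.
\]
Summing over an orthonormal frame gives $I_s\le n/(2s)+n$. Differentiating $s\mapsto P_{t-s}(p_s\log p_s)$, where $p_s=p_s(\cdot,y)$, and integrating in $y$, we find
\[
S_t-P_{t-\sigma}S_\sigma=\int_\sigma^tP_{t-s}I_s\dd s\le\frac n2\log\frac t\sigma+n\qquad\text{for }\sigma<t\le1.
\]
Take $t=r^2$ and $\sigma\le t/2$. By \eqref{eq:gauss} and \eqref{eq:chain},
\[
\log\frac{\mass(B_r(x))}{r^n}-C\le H_t(x)\le P_{t-\sigma}H_\sigma(x)+n\le(H_\sigma)_{B_r(x)}+C.
\]
We conclude by letting $\sigma\searrow0$.
\end{proof}

By item i) and doubling, the values of $\Xi$ on intersecting balls of comparable radii are comparable. We shall use this without further mention.

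The next lemma says that the volume ratio can be small only if the ball is close to a space of lower dimension. Its proof uses Serre's inequality \cite{Serre}: a smooth compactly supported field $M$ of positive semidefinite symmetric matrices on $\RR^k$, $k\ge2$, satisfies
\[
\big\|(\det M)^{1/k}\big\|_{L^{k/(k-1)}}\le C_k\|\Div M\|_{L^1}.
\]
For $k=1$ this is elementary, with the $L^\infty$ norm on the left.

\begin{lem}\label{lem:noncollapse}
For every $\epsilon>0$ there is $c=c(N,\epsilon)>0$ such that $v(y,1)\ge c$ whenever $(\YY,\dist,\mass,y)\in\CC_k$ has distance at least $\epsilon$ from $\CC_{k-1}$.
\end{lem}

\begin{proof}
Otherwise there are such spaces $(\YY_i,y_i)\to(\YY,y)$ with $v(y_i,1)\to0$. All of them, and the limit, have essential dimension $k$. In this proof constants may depend on the sequence, but not on $i$.

Gradients of regular functions generate the tangent module of $\YY$. Hence there is a map $u=(u^1,\dots,u^k)$ with regular components whose Gram determinant is positive on a subset of $B_1(y)$ of positive measure. The maps $u_i$ are $\Lambda$-Lipschitz for some $\Lambda$, and their Gram matrices $G_i$ converge strongly. So there are $c>0$ and sets $E_i\subseteq B_1(y_i)$ with $\mass_i(E_i)\ge c$ and $G_i\ge c\,\mathrm{Id}$ on $E_i$.

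Let $\zeta_i\coloneqq(2-\dist(y_i,\cdot))^+$ and consider on $\RR^k$ the measures
\[
M_i\coloneqq(u_i)_*(\zeta_iG_i\,\mass_i),\qquad\nu_i\coloneqq(u_i)_*(\mass_i|_{E_i}).
\]
Then $M_i\ge c\,\nu_i\,\mathrm{Id}$. By the chain rule, the divergence of the $\alpha$-th row of $M_i$ is $(u_i)_*(\Div(\zeta_i\nabla u_i^\alpha)\mass_i)$, which has bounded mass. Serre's inequality, applied to mollifications of $M_i$, shows that $\nu_i$ has a density $f_i$ which is bounded in $L^{k/(k-1)}$.

Almost every $x\in E_i$ is a density point of $E_i$ and is mapped to a Lebesgue point of $f_i$. Since $\mass_i(E_i\cap B_r(x))\le\nu_i(B_{\Lambda r}(u_i(x)))$, we get $\Theta_i(x)\le\Lambda^kf_i(u_i(x))$. By Chebyshev's inequality, $\Theta_i\le C$ on a subset of $B_1(y_i)$ of measure at least $c/2$. Proposition \ref{prop:density} i) then gives $(\log\Theta_i)_{B_1(y_i)}\le C$. This contradicts $v(y_i,1)\to0$.
\end{proof}

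For the rest of this section we fix $\RCD(-\delta_i,N)$ spaces $(\XX_i,\dist_i,\mass_i,x_i)$ of essential dimension $n$, with $\delta_i\to0$. We assume that they converge to an unbounded space $(\YY,\dist,\mass,y)$ of essential dimension $k<n$, and we set $j\coloneqq n-k$.

By Proposition \ref{prop:density} i) and scaling, the functions $h_i\coloneqq\log\Theta_i-(\log\Theta_i)_{B_1(x_i)}$ are bounded in $L^2(B_R(x_i))$ for every $R$. We pass to a subsequence along which they converge weakly in $L^2_{\rm loc}$ to a function $h$, and we define
\[
\beta\coloneqq\log\Theta_\YY-(\log\Theta_\YY)_{B_1(y)}-h.
\]
Here $\Theta_\YY$, like $v_\YY$ below, is computed with the dimension $k$. By lower semicontinuity, $\beta$ satisfies \eqref{eq:bmo} on all balls of $\YY$. Since spheres are negligible, averages on balls pass to the limit. Thus $\beta_{B_1(y)}=0$ and
\begin{equation}\label{eq:ratio}
\lim_{i\to\infty}\frac{v(z_i,r)}{v(x_i,1)}=\frac{v_\YY(z,r)}{v_\YY(y,1)}\,r^{-j}\exp\big(\beta_{B_r(z)}\big)\qquad\text{whenever }z_i\to z\text{ and }r>0.
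\end{equation}
The following is the precise form of \eqref{eq:heuristic}.

\begin{prop}\label{prop:hidden}
For every $u\in D(\Delta)$ and every non-negative $\rho\in\LIP_c(\YY)$,
\begin{equation}\label{eq:hidden}
\Big(\int\beta\Div(\rho\nabla u)\dd\mass\Big)^2\le j\,\Gamma_2[u;\rho]\int\rho\dd\mass.
\end{equation}
\end{prop}

\begin{proof}
Both sides are continuous in $u$ for the graph norm. They are also continuous in $\rho$ along $W^{1,2}$-convergent sequences with uniformly bounded supports and Lipschitz constants. We may therefore assume that $u$ is regular and that $\rho=\Phi(f)$, where $f$ is regular and $\Phi\ge0$ is smooth and vanishes near $0$.

Set $\rho_i\coloneqq\Phi(f_i)$. By \eqref{eq:gauss} these functions have uniformly bounded supports. By Section \ref{sub:conv},
\[
\Gamma_2[u_i;\rho_i]=\int\Big(\Delta u_i\Div(\rho_i\nabla u_i)+\frac12|\nabla u_i|^2\Delta\rho_i\Big)\dd\mass_i\longrightarrow\Gamma_2[u;\rho].
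\]
Hence \eqref{eq:bochner} yields
\begin{equation}\label{eq:limhess}
\limsup_{i\to\infty}\int\rho_i|\Hess u_i|^2\dd\mass_i\le\Gamma_2[u;\rho].
\end{equation}
Applying Proposition \ref{prop:density} ii) on $\YY$ and on $\XX_i$ and subtracting, we get
\begin{equation}\label{eq:losttrace}
\int\beta\Div(\rho\nabla u)\dd\mass=\int\rho\tr\Hess u\dd\mass-\lim_{i\to\infty}\int\rho_i\tr\Hess u_i\dd\mass_i.
\end{equation}

Let $T$ be a finite sum of tensors $\chi\,\nabla\varphi\otimes\nabla\psi$ with $\chi,\varphi,\psi$ regular, and let $T_i$ be the corresponding tensors on $\XX_i$. With $\omega\coloneqq\rho\chi$, the definition of the Hessian gives
\begin{multline*}
2\int\omega\Hess u(\nabla\varphi,\nabla\psi)\dd\mass\\
=\int\Big((\nabla\varphi\cdot\nabla\psi)\Div(\omega\nabla u)-(\nabla u\cdot\nabla\varphi)\Div(\omega\nabla\psi)-(\nabla u\cdot\nabla\psi)\Div(\omega\nabla\varphi)\Big)\dd\mass,
\end{multline*}
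and likewise on $\XX_i$. It follows that $\int\rho_i\,T_i:\Hess u_i\dd\mass_i\to\int\rho\,T:\Hess u\dd\mass$. So in \eqref{eq:losttrace} we may replace the two traces with $(g-T):\Hess u$ and $(g_i-T_i):\Hess u_i$.

Now $|g_i-T_i|^2=n-2\tr T_i+|T_i|^2$, whereas $|g-T|^2=k-2\tr T+|T|^2$. Therefore
\[
\lim_{i\to\infty}\int\rho_i|g_i-T_i|^2\dd\mass_i=j\int\rho\dd\mass+\alpha^2,\qquad\text{where }\alpha^2\coloneqq\int\rho|g-T|^2\dd\mass.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:bochner} and \eqref{eq:limhess},
\[
\Big|\int\beta\Div(\rho\nabla u)\dd\mass\Big|\le\Big(\alpha+\Big(j\int\rho\dd\mass+\alpha^2\Big)^{1/2}\Big)\Gamma_2[u;\rho]^{1/2}.
\]
The tensors $T$ are dense in $L^2(\rho\mass)$, so that $\alpha$ can be taken arbitrarily small.
\end{proof}

We now restrict \eqref{eq:hidden} to geodesics.

\begin{lem}\label{lem:rays}
Let $o\in\YY$ and consider the decomposition \eqref{eq:polar}. For $\mathfrak q$-a.e.\ $q$, the function $\beta_q\coloneqq\beta\circ\gamma_q$ belongs to $W^{1,2}_{\rm loc}(0,\ell_q)$ and, in the sense of distributions,
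\begin{equation}\label{eq:ray}
-(\log w_q)''\ge\frac{(\beta_q')^2}j.
\end{equation}
\end{lem}

\begin{proof}
Let $(\mu_t)$ be a $W_2$-geodesic as in Section \ref{sub:transport}, and set $E(t)\coloneqq\Ent(\mu_t)$ and $B(t)\coloneqq\int\beta\dd\mu_t$. We claim that $B\in W^{1,2}_{\rm loc}(0,1)$ and
\begin{equation}\label{eq:displ}
E''\ge(B')^2/j.
\end{equation}
Define $E_\epsilon,B_\epsilon$ in the same way along the entropic interpolation. Let $0\le\chi_R\le1$ be $1$-Lipschitz, compactly supported, and equal to $1$ on $B_R(y)$. The measure $\mathbf\Gamma_2(\vartheta^\epsilon_t)$ is non-negative, so \eqref{eq:GT} and \eqref{eq:hidden} give
\[
E_\epsilon''(t)\ge\Gamma_2[\vartheta^\epsilon_t;\chi_R\rho^\epsilon_t]\ge\frac1j\Big(\int\beta\Div(\chi_R\rho^\epsilon_t\nabla\vartheta^\epsilon_t)\dd\mass\Big)^2.
\]
By \eqref{eq:gauss}, the field $\rho^\epsilon_t\nabla\vartheta^\epsilon_t$ and its divergence have Gaussian decay, locally uniformly in $t\in(0,1)$. By the John--Nirenberg inequality,
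\begin{equation}\label{eq:growth}
\|\beta\|_{L^p(B_R(y))}\le C_pR^{N/p}\log R\qquad\text{for }R\ge2\text{ and }p<\infty.
\end{equation}
We can thus let $R\to\infty$ and obtain $E_\epsilon''\ge(B_\epsilon')^2/j$. If $G$ is the Green function of $(0,1)$, this implies
\[
E_\epsilon(t)+\frac1j\int_0^1G(t,s)B_\epsilon'(s)^2\dd s\le(1-t)E(0)+tE(1).
\]
The measures $\mu^\epsilon_t$ have uniformly bounded densities and second moments. By H\"older's inequality on dyadic annuli and \eqref{eq:growth} with $p$ large, the tails of $\int|\beta|\dd\mu^\epsilon_t$ are uniformly small. Hence $B_\epsilon\to B$ pointwise and boundedly. By lower semicontinuity, $B\in W^{1,2}_{\rm loc}(0,1)$ and the last inequality holds for $E$ and $B$. The same argument applies to the restriction of the geodesic to any subinterval. This says that $E$ minus a second primitive of $(B')^2/j$ is convex, which is \eqref{eq:displ}.

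Fix $0<a<b$ and $\Lambda>1$. Let $Q'\subseteq Q$ be a set of positive measure on which $\ell_q>b$ and $\Lambda^{-1}\le w_q\le\Lambda$ in $[a,b]$. Let $\theta$ be a smooth even probability density supported in $(-\lambda,\lambda)$, with $\lambda$ small, and set
\[
\mu_t\coloneqq\fint_{Q'}(\gamma_q)_*\big(\theta(\cdot-t)\mathcal L^1\big)\dd\mathfrak q,\qquad t\in[a+\lambda,b-\lambda].
\]
These measures have bounded densities and supports. Translation along the rays gives $W_2(\mu_t,\mu_{t'})\le|t-t'|$, and testing with $\dist(o,\cdot)$ gives the opposite inequality. So $(\mu_t)$ is a geodesic, and along it
\[
E=\mathrm{const}-\fint_{Q'}\theta*\log w_q\dd\mathfrak q,\qquad B=\fint_{Q'}\theta*\beta_q\dd\mathfrak q.
\]
Let $\varphi,\psi\in C^\infty_c(a,b)$ with $\varphi\ge0$. We test \eqref{eq:displ} with $\varphi$, use $(B')^2/j\ge2\psi B'-j\psi^2$, and let $\lambda\searrow0$. We find that
\begin{equation}\label{eq:linear}
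\int\big(-\varphi''\log w_q+2(\varphi\psi)'\beta_q+j\varphi\psi^2\big)\dd t
\end{equation}
has non-negative average over $Q'$. Let $a,b,\Lambda,\varphi,\psi$ range over countable dense families. Since $Q'$ is arbitrary, for a.e.\ $q$ the quantity \eqref{eq:linear} is non-negative for all $\varphi,\psi\in C^\infty_c(0,\ell_q)$ with $\varphi\ge0$. Choosing $\varphi=1$ on a given compact interval and $\psi$ supported there, we get $\beta_q\in W^{1,2}_{\rm loc}$. Letting $\psi\to\beta_q'/j$ in $L^2_{\rm loc}$, we get \eqref{eq:ray}.
\end{proof}

The exponent in Theorem \ref{thm:main} comes from the next estimate.

\begin{prop}\label{prop:packing}
Let $\eta\in(0,1)$ and $r\in(0,1]$, and let $S\subseteq\bar B_1(y)$ be $r$-separated. Then
\[
\sum_{z\in S}\mass(B_r(z))\exp\big(-2\beta_{B_r(z)}\big)\le C(N,\eta)\,r^{1-j-\eta}.
\]
\end{prop}

\begin{proof}
In this proof $C$ may depend on $\eta$. As $\YY$ is unbounded, there is $y'$ with $\dist(y,y')=5$. Let $o\in B_1(y')$, so that $2<\dist(o,\cdot)<8$ on $B_2(y)$. For $x=\gamma_q(t)$ in the decomposition \eqref{eq:polar}, set
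\[
\tau(x)\coloneqq\min\{1,\ell_q-t\},\qquad M(o,x)\coloneqq\gamma_q(t/2),\qquad F(x)\coloneqq e^{2\beta(M(o,x))-2\beta(x)}\,\tau(x)^{j-1+\eta}.
\]

\emph{Step 1.} We show that
\begin{equation}\label{eq:F}
\int_{B_2(y)}F\dd\mass\le C.
\end{equation}
Fix $q$ satisfying \eqref{eq:ray} and let $\kappa\coloneqq N-(\log w_q)'$. The function $\kappa$ is non-decreasing and $(\beta_q')^2\le j\kappa'$ almost everywhere. By \eqref{eq:mcp}, we have $1\le\kappa\le2N/\tau$ on $[1,\ell_q)$. On this interval
\[
-2\beta_q'\le\kappa+\frac{(\beta_q')^2}\kappa\le\kappa+j\frac{\kappa'}\kappa.
\]
For $2<t<\min\{8,\ell_q\}$, integration over $[t/2,t]$ gives
\[
2\beta_q(t/2)-2\beta_q(t)\le4N+\log\frac{w_q(t/2)}{w_q(t)}+j\log\frac{2N}\tau.
\]
Using \eqref{eq:mcp} once more, we deduce that
\[
F(\gamma_q(t))\,w_q(t)\le C\,\tau^{\eta-1}w_q(t/2)\le C\,\tau^{\eta-1}\int_{1/2}^1w_q\dd s.
\]
The integral of $\tau^{\eta-1}$ over these values of $t$ is at most $6+1/\eta$. Integrating in $q$, we bound the left-hand side of \eqref{eq:F} by $C\mass(B_1(o))\le C$.

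\emph{Step 2.} The balls $B^z\coloneqq B_{r/2}(z)$, $z\in S$, are disjoint and contained in $B_2(y)$. We show that
\begin{equation}\label{eq:tau}
\fint_{B^z}\log\tau\dd\mass\ge\log r-C.
\end{equation}
Let $\epsilon<1/2$. If a ray meets $B^z\cap\{\tau<\epsilon r\}$, it does so at times in $(\ell_q-\epsilon r,\ell_q)$. By \eqref{eq:mcp}, the $w_q$-measure of this interval is at most $C\epsilon$ times that of $(\ell_q-r,\ell_q-r/2)$, and the latter interval is mapped into $B_{2r}(z)$. Hence
\[
\mass(B^z\cap\{\tau<\epsilon r\})\le C\epsilon\,\mass(B_{2r}(z))\le C\epsilon\,\mass(B^z),
\]
which implies \eqref{eq:tau}.

\emph{Step 3.} Assume $S\ne\varnothing$. Let $Z\coloneqq\sum_{z\in S}\mass(B^z)\exp(-2\beta_{B^z})$. Let $\mu=f\mass$ be the probability measure with $f\coloneqq Z^{-1}\exp(-2\beta_{B^z})$ on each $B^z$. By Jensen's inequality and \eqref{eq:F}, we have $\int\log(F/f)\dd\mu\le C$. Moreover $\int(-2\beta-\log f)\dd\mu=\log Z$. Taking \eqref{eq:tau} into account, we obtain
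\[
\log Z\le(j-1+\eta)\log\frac1r-2\int\beta(M(o,x))\dd\mu(x)+C.
\]
This holds for every $o\in B_1(y')$, and $\mu$ does not depend on $o$. For a.e.\ pair $(o,x)$, the point $M(o,x)$ is the unique midpoint of $o$ and $x$. By \eqref{eq:polar} and \eqref{eq:mcp} with center $x$, the map $M(\cdot,x)$ pushes $\mass|_{B_1(y')}$ to a measure bounded by $2^N\mass|_{B_8(y)}$. Thus
\[
\fint_{B_1(y')}\int|\beta(M(o,x))|\dd\mu(x)\dd\mass(o)\le C\int_{B_8(y)}|\beta|\dd\mass\le C.
\]
Averaging in $o$ gives $Z\le Cr^{1-j-\eta}$. Finally, doubling and \eqref{eq:bmo} allow us to replace $B^z$ with $B_r(z)$.
\end{proof}

\subsection{Proof of the main results}\label{sub:proofs}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Inequality \eqref{eq:mink} follows from \eqref{eq:quant}, applied to a maximal $r$-separated set, and from Proposition \ref{prop:density} iii). We prove \eqref{eq:quant} by induction on $k$, for fixed $n$ and for all $\eta$.

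Set $j\coloneqq n-k$. If $k\ge2$, let $\delta'$ be the constant given by the theorem for $k-1$ and $\eta/2$; the corresponding exponent is $j+2-\eta/2$. If $k=1$, set $\delta'\coloneqq1$. Then $\DD^0_{\delta',r}$ is empty, and the statement for $k-1$ holds trivially. In this proof constants depend on $N$ and $\eta$.

\emph{Step 1.} We claim that there is $C_0$ such that the following holds for every $\varrho=2^{-l}$, $l\ge1$. Let $(\XX_i,x_i)$ be $\RCD(-\delta_i,N)$ spaces of essential dimension $n$, with $\delta_i\to0$ and $\mathrm{dist}_k(x_i,1)\to0$. Let $S_i\subseteq B_1(x_i)$ be $\varrho$-separated. Then
\begin{equation}\label{eq:limsup}
\limsup_{i\to\infty}\sum_{x\in S_i}\frac{\Xi(x,\varrho)}{\Xi(x_i,1)}\le C_0\,\varrho^{j+1-\eta/2}.
\end{equation}
The point is that $C_0$ does not depend on $\varrho$. We may assume that the upper limit is a limit and that $(\XX_i,x_i)\to(\YY,y)\in\CC_k$.

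By the inductive hypothesis, the points of $S_i\cap\DD^{k-1}_{\delta',\varrho}$ contribute at most $C\varrho^{j+2-\eta/2}$ to the sum. For every other $x\in S_i$, there is a smallest power of two $t\in[\varrho,1]$ with $\mathrm{dist}_{k-1}(x,t)>\delta'$. Let $S_i^t$ be the set of points with a given value of $t$, and let $Z_i^t$ be a maximal $t$-separated subset of $S_i^t$. For $z\in Z_i^t$ and large $i$ we have
\begin{equation}\label{eq:below}
\sum_{x\in S_i^t\cap B_t(z)}\Xi(x,\varrho)\le C\Big(\frac\varrho t\Big)^{j+2-\eta/2}\Xi(z,t).
\end{equation}
This is trivial if $t=\varrho$. If $t>\varrho$, cover $B_t(z)$ with a bounded number of balls of radius $t/2$ and multiply the distance by $2/t$. The points of $S_i^t$ then lie in $\DD^{k-1}_{\delta',2\varrho/t}$, so the inductive hypothesis applies in each ball.

Along a further subsequence, each $Z_i^t$ has constant cardinality and converges to a $t$-separated set $Z^t\subseteq\bar B_1(y)$. If all these sets are empty, \eqref{eq:limsup} is proved. Otherwise, note that $\mathrm{dist}_{k-1}(z,t)\ge\delta'$ for $z\in Z^t$. Hence $\YY$ has essential dimension exactly $k$, and $v_\YY(z,t)\ge c(N,\delta')$ by Lemma \ref{lem:noncollapse}. Also $v_\YY(y,1)\le C$ by Proposition \ref{prop:density} iii). We pass to a subsequence along which $\beta$ is defined. By \eqref{eq:ratio} and Proposition \ref{prop:packing},
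\[
\lim_{i\to\infty}\sum_{z\in Z_i^t}\frac{\Xi(z,t)}{\Xi(x_i,1)}
=t^{2j}\sum_{z\in Z^t}\frac{v_\YY(y,1)^2}{v_\YY(z,t)^2}\,\mass(B_t(z))\exp\big(-2\beta_{B_t(z)}\big)\le C\,t^{j+1-\eta/2}.
\]
Together with \eqref{eq:below}, this shows that $S_i^t$ contributes at most $C(\varrho/t)\varrho^{j+1-\eta/2}$ in the limit. Since $\sum_t\varrho/t\le2$, we obtain \eqref{eq:limsup}.

\emph{Step 2.} Fix $\varrho$ so that $C_0\varrho^{\eta/2}\le1/2$. Arguing by contradiction, Step 1 provides $\delta\in(0,1)$ such that, in every $\RCD(-\delta,N)$ space of essential dimension $n$,
\begin{equation}\label{eq:step}
\sum_{x\in S'}\Xi(x,\varrho t)\le\varrho^{j+1-\eta}\,\Xi(z,t)
\end{equation}
whenever $t\le1$, $\mathrm{dist}_k(z,t)\le\delta$, and $S'\subseteq B_t(z)$ is $\varrho t$-separated.

Let $S$ be as in the statement, and choose $m\ge0$ with $\varrho^{m+1}<r\le\varrho^m$. For $0\le l\le m$, let $S_l$ be a maximal $\varrho^l$-separated subset of $S$. The balls $B_{\varrho^l}(z)$, $z\in S_l$, cover $S$, and $\mathrm{dist}_k(z,\varrho^l)\le\delta$. By \eqref{eq:step},
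\[
\sum_{x\in S_{l+1}}\Xi(x,\varrho^{l+1})\le\varrho^{j+1-\eta}\sum_{z\in S_l}\Xi(z,\varrho^l)\qquad\text{for }0\le l<m.
\]
By doubling and the comparability of $\Xi$, we also have
\[
\sum_{z\in S_0}\Xi(z,1)\le C\,\Xi(x_0,1),\qquad\sum_{x\in S}\Xi(x,r)\le C\sum_{z\in S_m}\Xi(z,\varrho^m).
\]
These inequalities together give \eqref{eq:quant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\eta\in(0,1)$ with $s<n-k+1-\eta$, and let $\delta$ be given by Theorem \ref{thm:quant}. The set $\DD^k$ is covered by countably many sets of the form
\[
E=\{x\in B_R(x_0):\mathrm{dist}_k(x,t)\le\delta\text{ for every }t\le R\},\qquad\text{with }R^2K\ge-\delta.
\]
After rescaling we can assume $R=1$, so that $E\subseteq\DD^k_{\delta,r}$ for every $r\in(0,1]$. If $S$ is a maximal $r$-separated subset of $E$, then the balls $B_r(x)$, $x\in S$, cover $E$. By Proposition \ref{prop:density} iii) and \eqref{eq:quant},
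\[
\sum_{x\in S}\frac{\mass(B_r(x))}{r^s}\le C\,r^{n-k+1-\eta-s}\,\Xi(x_0,1).
\]
Letting $r\searrow0$ gives $\HH^{-s}(E)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cap}]
The first assertion is the case $k=n-1$ of Theorem \ref{thm:main}, and is trivial if $n=1$. For the second, cover $\DD^k$ with balls $B_{r_i}(x_i)$, $r_i\le1$, such that $\sum_ir_i^{-p}\mass(B_{r_i}(x_i))<\epsilon$. The function $f\coloneqq\sup_i(2-\dist(x_i,\cdot)/r_i)^+$ is at least $1$ on a neighborhood of $\DD^k$, and $\|f\|_{W^{1,p}}^p\le C(K,N,p)\epsilon$. The last assertion is the case $p=2$, $k=n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use a weighted variant of the metric horn of \cite{CC}. Let $j\coloneqq n-k$ and let $\epsilon,\lambda\in(0,1)$ be small. Set $p\coloneqq1+\epsilon$ and $b\coloneqq11j\epsilon$. On $\Omega\coloneqq(0,1)\times(-1,1)^j$ consider the metric and the measure
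\[
g=\mathrm dr^2+f(r)^2|\mathrm dy|^2,\quad e^{-W}\mathrm{vol}_g,\qquad\text{where }f(r)\coloneqq\lambda r^p,\quad W\coloneqq-b\log r+\frac\epsilon2|y|^2.
\]
Let $\mathsf H$ be the completion of $\Omega$. In $\mathsf H$, the set $\{r=0\}$ is a single point $o$.

Write a tangent vector, in the natural orthonormal frame, as $\xi=(r\alpha,f\zeta)$ with $\alpha\in\RR$ and $\zeta\in\RR^j$. The formulas for warped products give
\begin{align*}
(\Ric+\Hess W)(\xi,\xi)&=(b-jp\epsilon)\alpha^2-2p\epsilon\,\alpha\,y\cdot\zeta+\Big(\epsilon-\frac{f^2}{r^2}\big(p\epsilon+(j-1)p^2+bp\big)\Big)|\zeta|^2,\\
\mathrm dW(\xi)&=-b\alpha+\epsilon\,y\cdot\zeta.
\end{align*}
As $p\le2$ and $|y|^2\le j$, the mixed term is at most $8j\epsilon\alpha^2+\frac\epsilon2|\zeta|^2$ in absolute value. Since $f/r\le\lambda$, we get
\[
\Big(\Ric+\Hess W-\frac{\mathrm dW\otimes\mathrm dW}{N-n}\Big)(\xi,\xi)\ge j\epsilon\,\alpha^2+\Big(\frac\epsilon2-C\lambda^2\Big)|\zeta|^2-\frac{C\epsilon^2}{N-n}\big(\alpha^2+|\zeta|^2\big).
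\]
This is non-negative if we choose first $\epsilon$ and then $\lambda$ small enough.

Next we check that minimizing geodesics of $\mathsf H$ between points $(r_1,y_1),(r_2,y_2)\in\Omega$ stay in $\Omega$. If $\lambda\sqrt j<1$, the distance between the two points is at most
\[
|r_1-r_2|+2\lambda\sqrt j\min\{r_1,r_2\}<r_1+r_2,
\]
so the geodesic avoids $o$. Along it, $r\le\max\{r_1,r_2\}$ and $y$ stays on the segment $[y_1,y_2]$. Otherwise, truncating $r$ or projecting $y$ would shorten the curve.

Thus $\Omega$ is a geodesically convex weighted manifold of full measure, whose Bakry--\'Emery tensor with dimension parameter $j+1+N-n=N-k+1$ is non-negative. Optimal transport between absolutely continuous measures takes place in $\Omega$, so the Riemannian argument of \cite{CMS,Sturm06} shows that $\mathsf H$ is $\mathrm{CD}(0,N-k+1)$. By locality of weak gradients, $\mathsf H$ is infinitesimally Hilbertian. By tensorization \cite{EKS}, $\XX\coloneqq\RR^{k-1}\times\mathsf H$ is an $\RCD(0,N)$ space, and its essential dimension is $n$.

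Since $p>1$, all tangent cones at the points of $\Sigma\coloneqq\RR^{k-1}\times\{o\}$ are isometric to $\RR^{k-1}\times[0,\infty)$. Hence $\Sigma\subseteq\DD^k$. A small ball of radius $r$ that meets $\Sigma$ has measure comparable to
\[
r^{k+jp+b}=r^{k-1}\,r^{j+1+12j\epsilon}.
\]
If $\epsilon$ is so small that $j+1+12j\epsilon\le s$, then $\HH^{-s}(\Sigma)\ge c\,\HH^{k-1}(\Sigma)>0$.
\end{proof}

\end{document}
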